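\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\yy}{\mathfrak{y}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Supp}{Supp}

\title{Resolution and flattening of definable analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
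We prove Hironaka's resolution and flattening theorems for complex analytic spaces definable in an arbitrary o-minimal structure: finitely many definable blow-ups suffice, with no compactness assumption. It follows that a reduced definable analytic space which is proper and generically finite over an algebraic space is algebraic. Grauert's direct image theorem, on the other hand, fails in every o-minimal structure.
\end{abstract}

\maketitle

\section{Introduction}

Definable analytic spaces are complex analytic spaces glued from finitely many charts whose equations are definable in a fixed o-minimal structure. They were introduced by Bakker, Brunebarbe and Tsimerman \cite{bbt}, building on work of Peterzil and Starchenko \cite{ps1,ps2}. They are the setting in which images of period maps and Shafarevich morphisms were shown to be algebraic \cite{bbt,bbt2}.

Bimeromorphic geometry rests on two theorems of Hironaka, resolution of singularities \cite{hir64} and flattening \cite{hir75}. For a definable space it is not enough to invoke their analytic versions. These produce sequences of blow-ups which are only locally finite, and they give no control of the centers near the frontier of a chart. The difficulty is absent for algebraic spaces \cite{hir64,rg}, and for compact spaces in structures containing $\R_\an$, where the definable and analytic categories agree \cite[Proposition 2.1]{bmu}. Here we prove both theorems for all definable analytic spaces and all o-minimal structures.

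\begin{defn}
A \emph{blow-up sequence} of a definable manifold $S$ is a composition $S'\to S$ of finitely many blow-ups along nowhere dense closed definable submanifolds. Given a morphism $X\to S$ and a coherent sheaf $F$ on $X$, the \emph{strict transform} of $F$ is the quotient of its pullback to $X\times_SS'$ by the subsheaf of $\OO_{S'}$-torsion.
\end{defn}

\begin{thm}\label{res}\hspace{1in}
\begin{enumerate}
\item\label{res1} Let $I$ be a coherent ideal with nowhere dense zero set on a definable manifold $S$. There is a blow-up sequence $S'\to S$, with centers over the zero set of $I$, such that $I\OO_{S'}$ is the ideal of a divisor with simple normal crossings support.
\item\label{res2} Let $X$ be a reduced definable analytic space. There is a definable manifold $X'$ and a proper bimeromorphic morphism $X'\to X$ which is an isomorphism over the smooth locus of $X$.
\end{enumerate}
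\end{thm}

\begin{thm}\label{flat}
Let $f:X\to S$ be a proper morphism from a definable analytic space to a definable manifold, and let $F$ be a coherent sheaf on $X$. There is a blow-up sequence $S'\to S$ such that the strict transform of $F$ is a coherent sheaf flat over $S'$.
\end{thm}

Theorem \ref{res} is obtained by showing that the canonical algorithm of Bierstone--Milman and W\l odarczyk \cite{bm97,bm08,wlo} is finite and definable. Most of the work is in Theorem \ref{flat}. Direct images cannot be used there, because Grauert's theorem is false for definable spaces (Example \ref{hopf}). The same example shows that Stein factorizations, constructed in \cite{bbt2} for seminormal sources, do not exist in general. We use instead the local flatteners of Hironaka, Lejeune-Jalabert and Teissier \cite{hlt}. We prove that their truncations along subvarieties come from global definable ideals, and then take a limit over blow-ups, in the manner of Zariski \cite{zar} and Hironaka \cite{hir75}, to show that truncations are enough.

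The first consequence is a definable Chow lemma.

\begin{cor}\label{chow}
Let $f:X\to S$ be a proper morphism to a definable manifold which is an isomorphism over the complement of a nowhere dense subvariety. Then some blow-up sequence $S'\to S$ factors through $f$.
\end{cor}
\begin{proof}
Apply Theorem \ref{flat} to $\OO_X$. The strict transform defines a closed subspace of $X\times_SS'$ which is flat, proper and generically an isomorphism over $S'$. It is therefore finite flat of degree one, and is the graph of a morphism $S'\to X$.
\end{proof}

Two algebraization theorems are known in this setting. The definable Chow theorem says that a closed analytic definable subset of an algebraic space is algebraic \cite{ps2}. The image theorem implies that a reduced definable analytic space which receives a proper surjective morphism from an algebraic space is algebraic \cite[\S4]{bbt}. We can now pass in the opposite direction.

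\begin{cor}\label{alg}
Let $X$ be a reduced definable analytic space with a proper morphism $f$ to an algebraic space $Y$. If $f$ is generically finite on each irreducible component of $X$, then $X$ is an algebraic space.
\end{cor}
\begin{proof}
By the image theorem and Theorem \ref{res} we may assume $X$ is smooth and connected. By the definable Chow theorem we may assume $f$ is surjective and $Y$ is reduced, and $f$ is then finite \'etale over a dense Zariski open subscheme $Y^\circ$. The cover $f^{-1}(Y^\circ)\to Y^\circ$ is algebraic by the Riemann existence theorem. Let $Y'$ be an algebraic resolution of the normalization of $Y$ in this cover. Then $X\times_YY'$ has an irreducible component $\Gamma$ which is proper and bimeromorphic over both $X$ and $Y'$. By Corollary \ref{chow} some blow-up sequence $Y''\to Y'$ factors through $\Gamma$. Its centers are algebraic by the definable Chow theorem, so $Y''$ is algebraic. As $Y''\to X$ is proper and surjective, the image theorem applies.
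\end{proof}

For compact $X$, Corollary \ref{alg} together with \cite[Proposition 2.1]{bmu} recovers the reduced case of Artin's theorem that Moishezon spaces are algebraic \cite{artin}. Without compactness, reducedness is necessary: thicken $\mathbb{G}_m$ by the non-algebraic line bundle of \cite[Example 3.2]{bbt}.

\subsection*{Notation}
We fix an o-minimal expansion of the real field. Spaces are separated, and algebraic spaces are of finite type over $\C$. A \emph{definable manifold} is a smooth definable analytic space, and a \emph{subvariety} is a closed analytic definable subset. Morphisms and coherent sheaves are definable unless we say otherwise, but stalks, fibers, flatness and properness refer to the analytification. We use the following facts from \cite[\S2]{bbt} and \cite{ps1}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The structure sheaf is coherent, and analytification of coherent sheaves is exact and faithful.
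\item\label{D2} Increasing chains of coherent subsheaves of a coherent sheaf are stationary, and so are decreasing chains of subvarieties.
\item\label{D3} A subvariety $W$ has finitely many irreducible components. They and the singular locus of $W$ are subvarieties, and the reduced ideal $I_W$ is coherent.
\item\label{D4} A holomorphic map with reduced source and definable graph is a morphism.
\end{enumerate}
By Remmert's theorem, the image of a subvariety under a proper morphism is a subvariety.

\section{Canonical resolution on definable manifolds}\label{sec:res}

In this section $M$ is a definable manifold of pure dimension. Our aim is to show that canonical resolution on $M$ takes finitely many steps and has definable centers.

We will twice use the following remark. A biholomorphism of definable manifolds which is definable on a dense definable open subset is definable, since its graph is the closure of a definable set. For example, let $Z\subset M$ be a closed definable submanifold. On a chart where $I_Z$ has generators $g_0,\dots,g_r$, the blow-up along $Z$ is the closure of the graph of $[g_0:\dots:g_r]$. By the remark these pieces glue to a definable manifold.

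For a coherent ideal $I$, let $\DD(I)$ be the ideal generated by $I$ and the first derivatives of its sections. It is coherent, because $M$ has a finite cover on which there are definable \'etale coordinates and finitely many definable generators of $I$. The zero set of $\DD^{\mu-1}(I)$ is the locus where $I$ has order at least $\mu$. It follows from \ref{D2} that an ideal with nowhere dense zero set has bounded order.

A \emph{marked ideal} $(I,E,\mu)$ consists of a coherent ideal, a finite ordered family $E$ of smooth divisors with normal crossings, and a positive integer. Its \emph{cosupport} is the locus where $I$ has order at least $\mu$. A \emph{resolution} is a finite sequence of blow-ups which makes the cosupport empty. Each center must be smooth, lie in the cosupport and have normal crossings with $E$. After each blow-up, the pullback of $I$ is divided by the $\mu$th power of the ideal of the exceptional divisor, and that divisor is appended to $E$.

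An analytic marked ideal has a \emph{canonical resolution} over every relatively compact open set. It commutes with local isomorphisms, up to omitting blow-ups with empty center \cite{wlo} (see also \cite{bm08} and \cite[Chapter 3]{kol}). We recall its construction, which is by induction on dimension. Components of the manifold on which $I$ vanishes are themselves taken as centers. On the rest one proceeds as follows.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} Suppose $I$ has \emph{maximal order}, meaning $\DD^\mu(I)=\OO$. A \emph{hypersurface of maximal contact} is the zero set of a section of $\DD^{\mu-1}(I)$ of order at most one, and these exist locally. When there is a global one, $I$ is first replaced by the coefficient ideal of its homogenization, which is built from $I$ by sums, products and $\DD$. One resolves the restrictions of this ideal to the $r$-fold intersections of the original members of $E$, for decreasing $r$, and then its restriction to the strict transform of the hypersurface. The centers so obtained are used as centers in the ambient manifold.
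\item\label{B} In general write $I=I_{\mathrm{mon}}I_{\mathrm{res}}$, where $I_{\mathrm{mon}}$ is a product of ideals of components of $E$ and $I_{\mathrm{res}}$ vanishes on no such component. Let $\nu$ be the largest order of $I_{\mathrm{res}}$ on the cosupport. If $\nu>0$, one resolves the companion ideal. This is a marked ideal of maximal order, equal to $I_{\mathrm{res}}$ or to a sum of powers of $I_{\mathrm{res}}$ and $I_{\mathrm{mon}}$, and resolving it lowers $\nu$.
\item\label{C} When $\nu=0$, one blows up components of intersections of members of $E$. The rule for choosing them depends only on the exponents of $I_{\mathrm{mon}}$, on $\mu$, and on the ordering and incidences of $E$.
\end{enumerate}

Call a definable marked ideal on $M$ \emph{tame} if there is one finite sequence of blow-ups with definable centers which restricts to the canonical resolution over every relatively compact open subset. It is enough to check this on an exhaustion of $M$.

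\begin{prop}\label{tame}
Every definable marked ideal is tame.
\end{prop}

We first check that the assertion is local.

\begin{lemma}\label{local}
Let $\widetilde M$ be the disjoint union of the members of a finite definable open cover of $M$. A marked ideal on $M$ whose pullback to $\widetilde M$ is tame is itself tame.
\end{lemma}
\begin{proof}
Let $\widetilde U\subset\widetilde M$ be a relatively compact open set meeting the image of each of the finitely many nonempty centers, and let $U\subset M$ be its image. As $\widetilde U\to U$ is a surjective local isomorphism, the canonical resolution over $U$ pulls back step by step to the one over $\widetilde U$. The sets $U$ exhaust $M$, and their canonical resolutions all have the same length, so these resolutions glue. The resulting centers are the images of the centers over $\widetilde M$, and hence are definable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
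We use induction on $\dim M$, the case of dimension zero being clear. There are finitely many components of $M$, so we may assume $I$ vanishes on none of them.

Suppose first that $I$ has maximal order. On each member of a finite cover, $\DD^{\mu-1}(I)$ has finitely many definable generators $u$. At every point some generator has $u\neq0$ or $du\neq0$, and these conditions are definable and open. Thus $M$ has a finite definable open cover on whose members there are definable hypersurfaces of maximal contact, possibly empty. By Lemma \ref{local} we may assume there is a global one. Step \ref{A} now consists of finitely many rounds, each of which is the canonical resolution of a marked ideal on a manifold of smaller dimension. If the earlier rounds were finite and definable, that marked ideal is definable, and so it is tame by induction. Hence $(I,E,\mu)$ is tame.

In general, $E$ has finitely many components by \ref{D3}, so $I_{\mathrm{mon}}$ and $I_{\mathrm{res}}$ are coherent ideals. The order of $I_{\mathrm{res}}$ is bounded, so $\nu$ makes sense on all of $M$. The companion ideal is definable, and is tame by the previous case. After finitely many repetitions we reach $\nu=0$. This agrees with step \ref{B} over any relatively compact open set above which the successive maxima are attained.

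Finally, the strata of $E$ have finitely many connected components. Step \ref{C} therefore runs in the same way over all relatively compact open sets which meet each of them. Its centers are unions of components of intersections of definable divisors, and are definable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
Part \eqref{res1} is Proposition \ref{tame} for $(I,\varnothing,1)$.

For part \eqref{res2} we may assume $X$ is irreducible. Recall how the canonical analytic desingularization $X'\to X^\an$ is obtained (\cite{wlo}, cf.\ \cite[Theorem 3.36]{kol}). One embeds $X$ locally in a manifold, runs the canonical resolution of $(I_X,\varnothing,1)$, and stops just before the center contains the strict transform of $X$. That strict transform is smooth, is isomorphic to $X$ over the smooth locus, and does not depend on the embedding. Apply Proposition \ref{tame} in each chart of a finite definable atlas of $X$. This covers $X'$ by finitely many definable manifolds. The transition maps are definable over the smooth locus of $X$, and so they are definable.
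\end{proof}

\section{Flatteners along subvarieties}\label{sec:flatteners}

Let $f:X\to S$ be a proper morphism of definable analytic spaces and $F$ a coherent sheaf on $X$. For $T\to S$ we write $X_T$ and $F_T$ for the base changes. We say $F$ is \emph{flat at} $s\in S$ if it is flat over $S$ at every point of $X_s$.

By \cite{hlt}, for each $s\in S$ there is an ideal $\pp_s\subset\mm_s\subset\OO_{S,s}$, the \emph{flattener}, with the following property. For every morphism of analytic germs $(T,t)\to(S,s)$,
\begin{equation}\label{univ}
F_T\text{ is flat at }t\quad\Longleftrightarrow\quad\pp_s\OO_{T,t}=0.
\end{equation}
(There is such an ideal for each point of $X_s$, and $\pp_s$ is their sum.) The flatteners are usually not the stalks of a coherent sheaf. The main result of this section is that their truncations along a subvariety are so generically.

\begin{prop}\label{trunc}
Let $W\subset S$ be an irreducible subvariety and $k\geq1$. There is a coherent ideal $J_k(W)\supset I_W^k$ on $S$ whose stalk is $\pp_w+I_{W,w}^k$ for all $w$ in a dense open subset of $W$.
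\end{prop}

We need two lemmas. The first is definable generic flatness. Its proof uses the classical description of depth by singularity sets; see \cite[Chapter II]{bs}.

\begin{lemma}\label{generic}
Suppose $S$ is reduced and irreducible of dimension $n$. There is a nowhere dense subvariety $N\subset S$ such that $F$ is flat at a smooth point $s$ if and only if $s\notin N$.
\end{lemma}
\begin{proof}
Let $Z_k\subset X$ be the set of points where $F_x$ is nonzero and has depth at most $k$. On a chart of $X$ which is closed in a definable open set $U\subset\C^m$, we have
\[
Z_k=\bigcup_{e\geq m-k}\Supp\mathcal{E}xt^e_{\OO_U}(F,\OO_U).
\]
By \ref{D1} this is a subvariety, and its dimension is at most $k$. With the convention $\dim\varnothing=-\infty$, put
\[
N=\{s\in S\mid \dim(Z_k\cap X_s)>k-n\text{ for some }k\}.
\]
Only finitely many $k$ matter. The set $N$ is definable because fiber dimension is definable. It is closed analytic by Remmert's theorems on fiber dimension and proper images, and it is nowhere dense because $\dim Z_k\leq k$.

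Let $s$ be a smooth point and $x\in X_s\cap\Supp F$. The module $F_x$ is flat over $\OO_{S,s}$ if and only if local coordinates at $s$ form an $F_x$-regular sequence. Equivalently, its localization at every prime of $\OO_{U,x}$ containing the ideal of $X_s$ has depth at least $n$. By the Auslander--Buchsbaum formula, this says that any such prime at which the projective dimension is at least $e$ has height at least $n+e$. Taking $e=m-k$, this is the condition $\dim_x(Z_k\cap X_s)\leq k-n$ for all $k$.
\end{proof}

If $S$ is a manifold, the $\OO_S$-torsion of $F$ is supported over $N$. It is therefore the union of the subsheaves annihilated by powers of $I_N$, and this union is stationary by \ref{D2}. In particular, strict transforms are coherent.

\begin{lemma}\label{vanish}
Let $\alpha:G\to G'$ be a morphism of coherent sheaves on $X$.
\begin{enumerate}
\item\label{vanish1} Every irreducible subvariety $Z\subset S$ has a proper subvariety $Z'$ such that either $\alpha|_{X_Z}$ vanishes over $Z\setminus Z'$, or $\alpha|_{X_s}\neq0$ for all $s\in Z\setminus Z'$.
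\item\label{vanish2} The set $\{s\in S\mid\alpha|_{X_s}=0\}$ is definable, and its closure is a subvariety.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ and $Q$ be the image and cokernel of $\alpha|_{X_Z}$. If $f(\Supp P)\neq Z$, take $Z'=f(\Supp P)$. Otherwise use Lemma \ref{generic} to choose $Z'$ outside of which $Q$ is flat over $Z$. For $s\in Z\setminus Z'$, the nonzero sheaf $P|_{X_s}$ injects into $G'|_{X_s}$, and it is the image of $\alpha|_{X_s}$. This proves \eqref{vanish1}. By induction on dimension, the set in \eqref{vanish2} is a finite union of sets $Z\setminus Z'$, and the closure of such a set is $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trunc}]
We use induction on $k$. By Lemma \ref{generic}, $F_W$ is flat on a dense open subset of $W$. There $\pp_w\subset I_{W,w}$, so we may take $J_1(W)=I_W$.

Suppose $J=J_k(W)\subset I_W$ has been constructed. Define coherent sheaves on $W$ and $X_W$ respectively by
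\[
E=J/I_WJ,\qquad K=\ker\bigl(E\otimes_{\OO_S}F\to F/I_WJF\bigr).
\]
Let $w$ be a point at which $J_w=\pp_w+I_{W,w}^k$. Let $D\subset E_w$ be a submodule, and $J'\subset J_w$ its preimage. Then $J_w^2\subset J'$, and $F$ is flat modulo $J_w$. By the local criterion for flatness \cite[Theorem 22.3]{mat}, $F$ is flat modulo $J'$ if and only if $(J_w/J')\otimes F\to F/J'F$ is injective along $X_w$. The kernel of this map is the image of $K$. Hence, by \eqref{univ},
\begin{equation}\label{content}
\pp_w\subset J'\quad\Longleftrightarrow\quad K\to(E_w/D)\otimes F\text{ is zero at every point of }X_w.
\end{equation}

Let $L=\operatorname{Spec}\operatorname{Sym}E$ be the linear space over $W$ whose fiber $L_w$ is dual to the vector space $E(w)=E_w/\mm_wE_w$. It is a definable analytic space, as one sees from a presentation of $E$ on a finite cover. Let $L'\subset L$ be the set of functionals $\lambda\in L_w$ for which the composition
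\[
K|_{X_w}\longrightarrow E(w)\otimes F|_{X_w}\xrightarrow{\ \lambda\ }F|_{X_w}
\]
is zero. These compositions are the fibers of a morphism of coherent sheaves on $X_L$, which is proper over $L$. By Lemma \ref{vanish}\eqref{vanish2}, $L'$ is definable and its closure $\overline{L'}$ is a subvariety. It contains the zero section, whose conormal sheaf is $E$. Let $E'\subset E$ be the image of the ideal of $\overline{L'}$; this is a coherent subsheaf by \ref{D3}. We define $J_{k+1}(W)$ to be the preimage of $E'$ in $J$. It contains $I_WJ\supset I_W^{k+1}$.

The fibers of $L'$ are linear subspaces, and a definable map is continuous on a dense open set. So there is a dense open subset $W^\circ$ of the smooth locus of $W$ over which $E$ is locally free and $L'$ is a continuous subbundle of $L$. There $L'$ is closed, hence analytic, hence a holomorphic subbundle. Thus over $W^\circ$ the sheaf $E'$ is the subbundle annihilated by $L'$.

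It follows that $K\to(E/E')\otimes F$ restricts to zero on every fiber over $W^\circ$. By Lemma \ref{vanish}\eqref{vanish1}, after shrinking $W^\circ$ it is zero over $W^\circ$. We may also assume that the inductive hypothesis holds on $W^\circ$. Let $w\in W^\circ$, and let $D\subset E_w$ be the image of $\pp_w$. By \eqref{content} applied to $E'_w$, we have $D\subset E'_w$. By \eqref{content} applied to $D$, every functional on $E(w)$ which kills the image of $D$ belongs to $L'$. Hence $D$ spans $E'(w)$, and $D=E'_w$ by Nakayama's lemma. Therefore
\[
J_{k+1}(W)_w=\pp_w+I_{W,w}J_w=\pp_w+I_{W,w}^{k+1}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{flat}}

We keep the notation of the previous section and assume that $S$ is a connected definable manifold. The set $N$ of points at which $F$ is not flat is a nowhere dense subvariety, and $s\in N$ if and only if $\pp_s\neq0$.

We begin with two local facts. They are essentially in \cite{hlt,hir75}; we prove them in the form we need.

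\begin{lemma}\label{shrink}
Let $s\in N$.
\begin{enumerate}
\item\label{shrink1} The ideal $\pp_s$ contains a power of $I_{N,s}$.
\item\label{shrink2} If $\pp_s$ is principal, then for some $x\in X_s$ the $\OO_{S,s}$-torsion of $F_x$ is not contained in $\mm_sF_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
If \eqref{shrink1} fails, there is a holomorphic arc $\gamma$ with $\gamma(0)=s$, $\gamma^*\pp_s=0$, and $\gamma(t)\notin N$ for $t\neq0$. In local coordinates, let $G$ be the base change of $F$ along the submersion $(t,y)\mapsto\gamma(t)+y$, and let $\yy$ be the ideal generated by the coordinates $y$. Along the fiber over the origin, $G/\yy G$ is flat over the $t$-line, and so has no $t$-torsion. For every $k$, the kernel of
\[
(\yy^k/\yy^{k+1})\otimes G\to\yy^kG/\yy^{k+1}G
\]
is a subsheaf of a direct sum of copies of $G/\yy G$. It is supported on $t=0$, since $G$ is flat at $(t,0)$ for $t\neq0$. It therefore vanishes, and $G$ is flat at the origin by the local criterion. Then \eqref{univ} gives $\pp_s=0$, a contradiction.

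For \eqref{shrink2}, write $\pp_s=(a)$ with $0\neq a\in\mm_s$. By \eqref{univ}, $F$ is flat modulo $(a)$ but not modulo $a\mm_s$. By the local criterion there is $x\in X_s$ such that the map
\[
F_x/\mm_sF_x\to F_x/a\mm_sF_x,\qquad u\mapsto au
\]
is not injective. Thus $au=au'$ for some $u\notin\mm_sF_x$ and $u'\in\mm_sF_x$, and $u-u'$ is the required torsion element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We divide the proof into four steps.

\medskip\noindent\emph{Step 1: a tower.}
We construct blow-up sequences
\[
S=S_0\leftarrow S_1\leftarrow S_2\leftarrow\cdots
\]
and a countable set of coherent ideals on the $S_i$. We call these ideals, and their zero sets, \emph{distinguished}. Write $F_i$ for the strict transform of $F$ over $S_i$, and $N_i\subset S_i$ for the set where it is not flat. We require the following.
\begin{enumerate}[label=(\alph*)]
\item\label{a} The zero ideal and the ideals $I_{N_i}$ are distinguished. Sums, products and pullbacks of distinguished ideals are distinguished.
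\item\label{b} If $W\subset S_i$ is distinguished, so are $I_W$, the irreducible components of $W$, and the images of $W$ in $S_j$ for $j<i$. If $W$ is also irreducible, the ideals $J_k(W)$ which Proposition \ref{trunc} attaches to $F_i$ are distinguished.
\item\label{c} Every nonzero distinguished ideal becomes invertible on some $S_l$.
\end{enumerate}
To arrange this, suppose $S_0,\dots,S_i$ have been constructed. Close up the ideals already chosen under the operations in \ref{a} and \ref{b} on these spaces; the result is countable. Then use Theorem \ref{res}\eqref{res1} to make the pullback of one nonzero ideal invertible on $S_{i+1}$. A diagonal enumeration ensures that each ideal is eventually treated.

For $l\geq j$ the sheaf $F_l$ is the strict transform of $F_j$, and $N_l$ maps into $N_j$. We will prove that some $N_i$ is empty. Suppose to the contrary that none is.

\medskip\noindent\emph{Step 2: threads.}
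A \emph{thread} is a sequence $W=(W_i)$ of distinguished irreducible subvarieties $W_i\subset S_i$ such that $W_{i+1}$ maps onto $W_i$. The numbers $\dim W_i$ are nondecreasing and bounded, and we write $\dim W$ for their eventual value. Two nested threads of the same dimension are equal. We call $W$ \emph{bad} if $W_i\subset N_i$ for all $i$, or equivalently for all large $i$.

To a point $(s_i)\in\varprojlim S_i$ we attach the ring $R=\varinjlim\OO_{S_i,s_i}$. The transition maps are injective and local, so $R$ is a local domain. Each distinguished ideal $I$ generates an ideal $IR$, which is principal by \ref{c}. We call a proper ideal $\qq\subset R$ \emph{admissible} if, for distinguished $I$ and $J$, the inclusion $IJR\subset\qq$ implies $IR\subset\qq$ or $JR\subset\qq$.

\begin{claim}
Let $\qq$ be admissible. For each $i$ there is a smallest distinguished subvariety $V_i\subset S_i$ with $I_{V_i}R\subset\qq$. It contains $s_i$, and $V(\qq)=(V_i)$ is a thread.
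\end{claim}
\begin{proof}
Let $I$ be a distinguished ideal on $S_i$ with $IR\subset\qq$. By the Nullstellensatz, its stalk at $s_i$ contains a product of ideals of irreducible components of its zero set. So one such component $Z$ has $I_ZR\subset\qq$, and then the reduced ideal of the whole zero set also lies in $\qq$. Applying this to sums shows that the subvarieties in question, which include $S_i$, are closed under intersection. By \ref{D2} there is a smallest one $V_i$. The same observation shows that it is irreducible, and it contains $s_i$ because $\qq\neq R$.

The preimage of $V_i$ in $S_{i+1}$ is the zero set of a distinguished ideal lying in $\qq$, so it contains $V_{i+1}$. The ideal of the image of $V_{i+1}$ pulls back into $I_{V_{i+1}}$, so that image contains $V_i$.
\end{proof}

The images of the $N_i$ in $S$ form a decreasing chain of nonempty subvarieties, so by \ref{D2} they have a common point. As the maps $N_i\to S$ are proper, $\varprojlim N_i$ is nonempty. Applying the claim to one of its points and the maximal ideal of the associated ring shows that bad threads exist.

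\medskip\noindent\emph{Step 3: a very general point of a bad thread.}
Let $W$ be a bad thread of maximal dimension. The space $\varprojlim W_i$ is locally compact and surjects onto each $W_i$. Under a surjective holomorphic map of irreducible spaces, the image of a nonempty open set has nonempty interior. Hence a nowhere dense closed subset of $W_i$ has nowhere dense preimage in the limit. By Baire's theorem there is a point $(s_i)\in\varprojlim W_i$ such that, for all $i$,
\begin{itemize}
\item $s_i$ lies in no distinguished proper subvariety of $W_i$, and
\item for all $k$, the stalk of $J_k(W_i)$ at $s_i$ is $\pp_i+I_{W_i,s_i}^k$, where $\pp_i\neq0$ is the flattener of $F_i$ at $s_i$.
\end{itemize}
From now on $R$ is the ring attached to this point.

The fibers of the $F_i$ over the points $s_i$ are successive quotients of a coherent analytic sheaf on the compact space $X_{s_0}$. They are therefore equal for all $i\geq i_0$, for some $i_0$. We claim that
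\begin{equation}\label{notprincipal}
\pp_jR\text{ is not principal for }j\geq i_0.
\end{equation}
Otherwise $\pp_j\OO_{S_l,s_l}$ is principal and nonzero for some $l\geq j$. By \eqref{univ}, this ideal is the flattener at $s_l$ of the base change of $F_j$ to $S_l$. By Lemma \ref{shrink}\eqref{shrink2}, removing the torsion from that base change makes its fiber over $s_l$ strictly smaller. This contradicts the choice of $i_0$.

\medskip\noindent\emph{Step 4: a larger bad thread.}
Let $j\geq i_0$. Write $I_{W_j}R=a_jR$, so that $a_j$ is neither zero nor a unit, and set
\[
\qq_j=\bigcap_{k\geq1}a_j^kR.
\]
This ideal contains no power of $a_j$. In a local ring, any generating set of a principal ideal contains a generator. For a distinguished ideal $I$, the ideal $IR+a_j^kR$ is principal by \ref{a} and \ref{c}. So either $IR\subset\qq_j$, or $IR$ contains a power of $a_j$. It follows that $\qq_j$ is admissible.

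Likewise $\pp_jR+a_j^kR=J_k(W_j)R$ is principal. By \eqref{notprincipal} it is not generated by an element of $\pp_j$, so it is generated by $a_j^k$. As this holds for every $k$, we have $\pp_jR\subset\qq_j$. Lemma \ref{shrink}\eqref{shrink1} and admissibility now give $I_{N_j}R\subset\qq_j$, that is, $V(\qq_j)_j\subset N_j$. On the other hand, $V(\qq_j)_j$ is distinguished and contains $s_j$, so it contains $W_j$. It is not equal to $W_j$, since $a_j\notin\qq_j$. Thus
\begin{equation}\label{between}
W_j\subsetneq V(\qq_j)_j\subset N_j.
\end{equation}

Since $W_{j+1}$ maps into $W_j$, we have $a_jR\subset a_{j+1}R$ and $\qq_j\subset\qq_{j+1}$. The threads $V(\qq_j)$ therefore decrease with $j$. Their dimensions are eventually constant, so for large $j$ they are all equal to one thread $V$. By \eqref{between}, $V$ is bad and $\dim V>\dim W$. This contradicts the choice of $W$, and the theorem is proved.
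\end{proof}

We end by showing that Grauert's direct image theorem has no definable analogue, even for a semialgebraic vector bundle on a trivial family of compact manifolds over an algebraic base. The example exploits the familiar jumps in the cohomology of line bundles on a Hopf surface.

\begin{eg}\label{hopf}
Let $U=\{z\in\C^2\mid 1/3<|z|<1\}$. Identifying $z$ with $z/2$ for $|z|>2/3$ gives the Hopf surface $H=(\C^2\setminus\{0\})/2^\Z$ with a semialgebraic structure. Let $S=\C^*$ with coordinate $s$, and let $f:X=H\times S\to S$ be the projection. Let $F$ be the rank two bundle on $X$ whose sections are the pairs of functions $(u,v)$ on $U\times S$ satisfying
\[
u(z/2,s)=s\,u(z,s)+\frac{v(z,s)}{2-z_1},\qquad v(z/2,s)=v(z,s).
\]
Its transition matrix is rational, so $F$ is definable in every o-minimal structure.

Let $(u,v)$ be a holomorphic section over $H\times B$, where $B\subset S$ is open. By Hartogs's theorem $u$ and $v$ extend to $\{|z|<1\}\times B$. Comparing Taylor coefficients in $z$ shows that $v$ depends only on $s$ and that
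\[
u=v(s)\sum_{m\geq0}\frac{z_1^m}{2^{m+1}(2^{-m}-s)}.
\]
So $v$ must vanish at the points of $\Sigma=\{2^{-m}\mid m\geq0\}$ which lie in $B$. Conversely, for any such $v$ the series converges for $|z_1|<2$ and defines a section. Hence $(u,v)\mapsto v$ identifies $f^\an_*F^\an$ with the ideal of the infinite discrete set $\Sigma$.

The same formula embeds the definable direct image $f_*F$ in $\OO_S$. A coherent ideal of $\OO_S$ which vanishes on $\Sigma$ is zero, because a proper subvariety of $S$ is finite. Every morphism from a coherent sheaf to $f_*F$ is therefore zero. So in no o-minimal structure is $f_*F$ a coherent sheaf which analytifies to $f^\an_*F^\an$. If the structure contains $\R_\an$, then $f_*F$ has nonzero sections over small disks, and it is not coherent at all.

Finally, let $X'$ be the square-zero thickening of $X$ with structure sheaf $\OO_X\oplus F$. Suppose the Stein factorization of $X'^{\an}\to S^\an$ came from definable morphisms $X'\to Y\to S$. Direct images under finite morphisms are coherent and commute with analytification \cite[\S2]{bbt}, so the direct image of $\OO_Y$ would be a coherent sheaf with a nonzero morphism to $f_*F$. Thus $X'\to S$ has no definable Stein factorization.
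\end{eg}

\end{document}
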